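\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\e}{\epsilon}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\hhat}{\hat h}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sha}{\operatorname{Sha}}
\newcommand{\tors}{{\textup{tors}}}

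\begin{document}

\title[Nonvanishing of $p$-adic heights]{The $p$-adic sigma function and
Schneider's conjecture for almost all elliptic curves of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Schneider conjectured that the $p$-adic height on an elliptic curve
$E/\QQ$ with ordinary reduction at $p$ is nondegenerate. Ordering all
elliptic curves by height, we prove this for almost all curves of
analytic rank one. The exceptional set is bounded with a power saving,
and $p\ge5$ may range up to a small power of the height. We deduce the
$p$-adic Birch and Swinnerton-Dyer conjecture for the same curves at
good ordinary and nonsplit multiplicative primes in this range. The
proof counts rational values of the Mazur-Tate sigma function as the
curve varies, and it uses the recently announced classical Birch and
Swinnerton-Dyer formula in rank one.
\end{abstract}

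\maketitle

\tableofcontents

\section*{Introduction}

Let $E/\QQ$ be an elliptic curve, let $F_n$ be the division polynomials
of a minimal Weierstrass equation, and let $p\ge5$ be a prime at which
$E$ is \emph{ordinary}, by which we mean that the reduction is good
ordinary or multiplicative. The sigma function of Mazur and
Tate~\cite{MT} is a power series on the formal group of $E$ at $p$ that
satisfies
\begin{equation}
  \label{eq:sigmamult}
  \sigma(nQ)=\sigma(Q)^{n^2}F_n(Q).
\end{equation}
Write $d(Q)^2$ for the denominator of $x(Q)$. If $Q\in E(\QQ)$ has
nonsingular reduction at every prime, then $d$
satisfies~\eqref{eq:sigmamult} as well, up to sign. For such points in
the formal group one puts
\[
  h_p(Q)=\log_p\bigl(\sigma(Q)/d(Q)\bigr).
\]
This extends to a quadratic form on $E(\QQ)$. Up to a normalizing
constant, it is the canonical cyclotomic \emph{$p$-adic height};
see~\cite{MST} and~\cite[\S4]{SW}.

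The $p$-adic height enters directly into the $p$-adic behavior of
elliptic divisibility sequences. If $p$ is a good prime and $P$ has
order $m\ge2$ modulo $p$, then Silverman~\cite{Sil} shows that
\[
  F_{km}(P)=\sigma(kmP)\,\alpha^{k^2}\qquad(k\ge1)
\]
for a $p$-adic unit $\alpha$. His theorems on periodicity and on
algebraic $p$-adic limits (see also~\cite{KK}) need no further
information about $\alpha$. When $P$ is integral and has everywhere
nonsingular reduction, we have $\log_p\alpha=-m^2h_p(P)$. So the first
question about $\alpha$, whether it can be a root of unity, asks whether
a point of infinite order can have $p$-adic height zero.

For curves of rank one, the assertion that this never happens is
Schneider's conjecture~\cite{Sch}. Bertrand~\cite{Ber} proved it for
curves with complex multiplication, and there are generic results in
families of CM abelian varieties~\cite{BD}. Without complex
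multiplication, it can be verified numerically for a given curve and
prime~\cite{SW}, and Wuthrich~\cite{Wu} has shown how to carry such a
verification through a family of curves with a section. We know of no
earlier result that applies to a positive proportion of the curves of
rank one.

In this paper we prove the conjecture for almost all of them. Let
$\Fcal(X)$ be the set of elliptic curves
\[
  y^2=x^3+ax+b,\qquad a,b\in\ZZ,\qquad \max\{4|a|^3,27b^2\}\le X,
\]
such that no prime $\ell$ satisfies both $\ell^4|a$ and $\ell^6|b$.
Then $\#\Fcal(X)\asymp X^{5/6}$, and a positive proportion of these
curves have analytic rank one~\cite{BS}.

\begin{theorem}
\label{thm:main}
All but $O(X^{5/6-1/40})$ of the curves $E\in\Fcal(X)$ of analytic rank
one have the following property. For every prime $5\le p\le X^{1/1000}$
at which $E$ is ordinary, and every $P\in E(\QQ)$ of infinite order,
\[
  h_p(P)\ne0.
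\]
\end{theorem}

In rank one, the nonvanishing of $h_p$ is exactly what is needed to
show that the $p$-adic $L$-function has the order of vanishing predicted
by Mazur, Tate and Teitelbaum~\cite{MTT}. (At supersingular primes the
order is known for every curve of analytic rank one, by work of
Kobayashi~\cite{Kob}.)

\begin{corollary}
\label{cor:MTT}
Let $E$ and $p$ be as in Theorem~\ref{thm:main}, with $E$ outside the
exceptional set, and assume that the reduction at $p$ is not split
multiplicative. Then $L_p(E,s)$ has a simple zero at $s=1$, and the
$p$-adic Birch and Swinnerton-Dyer conjecture holds for $E$ at $p$.
\end{corollary}

The generator of a typical curve of rank one is expected to be enormous
and is not given by any formula, so congruence conditions on $a$ and $b$
give no evident control of its $p$-adic height. We use instead that
$h_p(P)=0$ forces the transcendental function $\sigma$ to take a rational
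value. The following theorem says that this is rare. It makes no
assumption on the rank. We write $\hhat$ for the N\'eron-Tate height.

\begin{theorem}
\label{thm:count}
Let $5\le p\le X$ and $B\ge1$. Consider the curves $E\in\Fcal(X)$ that
are ordinary at $p$ and have a point $P\in E(\QQ)$ with
\[
  0<\hhat(P)\le B\qquad\text{and}\qquad h_p(P)=0.
\]
These curves have $O_\e(p^{31}B^7X^\e)$ distinct $j$-invariants.
\end{theorem}

The proof follows the plan of Bombieri and Pila~\cite{BP} and of Pila
and Wilkie~\cite{PW} for counting rational points on transcendental
sets, but we need a bound that is a small power of the
\emph{logarithmic} height. The duplication formula for $\sigma$ allows
us to confine the points to algebraic curves. On such a curve they are
zeros of a solution of a linear differential equation of order at most
five, and we count these zeros as in Stoll's uniform version of
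Chabauty's method~\cite{Stoll}.

To apply Theorem~\ref{thm:count}, we need to bound the height of a
generator for most curves. This comes from the next estimate, whose
proof adapts Young's treatment of central values~\cite{Young}.

\begin{theorem}
\label{thm:average}
The sum of $L'(E,1)$ over the curves $E\in\Fcal(X)$ of analytic rank one
is $O_\e(X^{5/6+\e})$.
\end{theorem}

We pass from $L'(E,1)$ to $\hhat(P)$ by the classical Birch and
Swinnerton-Dyer formula in rank one, which we take from the recent
preprint~\cite{OAI}; see Theorem~\ref{thm:BSD}.
Theorems~\ref{thm:count} and~\ref{thm:average} do not depend on that
preprint, and Theorem~\ref{thm:main} uses only its consequence that the
analytic order of the Tate-Shafarevich group is at least $1$. The
outcome is that almost all generators have height at most about
$X^{1/12}$. Theorem~\ref{thm:main} then follows because
$\frac7{12}<\frac56$.

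Theorem~\ref{thm:count} is strongest for points of small height. The
curve and point attached to an elliptic divisibility sequence $(W_n)$ are
given by fixed rational functions of $W_2,W_3,W_4$~\cite{Ward}. Taking
$B=O(\log X)$, we obtain the following.

\begin{corollary}
Fix $p\ge5$. Consider the elliptic divisibility sequences with
$|W_2|,|W_3|,|W_4|\le X$ whose curve is nonsingular and ordinary at $p$,
and whose point has infinite order and $p$-adic height zero. Their
curves have $O_{p,\e}(X^\e)$ distinct $j$-invariants.
\end{corollary}

Our method does not decide Schneider's conjecture for any individual
curve. Also, at a split multiplicative prime the conjecture
of~\cite{MTT} involves a modified height, which we do not treat.

\section{The Mazur-Tate sigma function in a family}
\label{sec:sigma}

Let $a$ and $b$ be indeterminates, let $\Delta=4a^3+27b^2$, and let
$H(a,b)$ be the coefficient of $x^{p-1}$ in $(x^3+ax+b)^{(p-1)/2}$. An
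equation $y^2=x^3+ax+b$ over $\ZZ_p$ reduces to an ordinary elliptic
curve or a nodal cubic exactly when $H(a,b)$ is a unit. Let $\hat R$ be
the $p$-adic completion of $\ZZ_p[a,b,1/H]$. We put $z=-x/y$ and
$D=2y\,d/dx$, and we give $a,b,x,y$ the weights $4,6,2,3$. The
normalized Eisenstein series are denoted by $E_2,E_4,E_6$.

\begin{theorem}[Mazur-Tate]
\label{thm:MT}
There is a unique odd series $\sigma\in z+z^3\hat R[[z]]$ whose
logarithmic derivative $\zeta=D\sigma/\sigma$ satisfies
$D\zeta=\beta-x$ for some $\beta\in\hat R$. It
satisfies~\eqref{eq:sigmamult}, and $\sigma$ and $\beta$ are homogeneous
of weights $-1$ and $2$. On the Tate curve with differential $du/u$, they
specialize to $\beta=E_2(q)/12$ and
\[
  \sigma=\theta(u,q)=(u^{1/2}-u^{-1/2})
  \prod_{n\ge1}\frac{(1-q^nu)(1-q^nu^{-1})}{(1-q^n)^2}.
\]
\end{theorem}
\begin{proof}
See~\cite{MT}. The universal series over $\hat R$ is also constructed
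in~\cite{BG}.
\end{proof}

It is convenient to use $r=1/x$ as a parameter and to work with the two
even functions $v=x\sigma^2$ and $w=\sigma^2$. We have
\[
  v=V(r),\qquad w=rV(r),\qquad\text{with }V\in1+r\hat R[[r]].
\]
Formula~\eqref{eq:sigmamult} with $n=2$ says that doubling a point
replaces $(v,w)$ by
\begin{equation}
  \label{eq:Phi}
  \Phi(v,w)=\bigl(v^4-2av^2w^2-8bvw^3+a^2w^4,\;4w(v^3+avw^2+bw^3)\bigr).
\end{equation}

\begin{lemma}
\label{lem:invariant}
Let $a,b$ lie in an algebraically closed field of characteristic $0$,
with $\Delta\ne0$. If a curve $\Gamma\subset\Aff^2$ satisfies
$\Phi(\Gamma)\subset\Gamma$, then some component of $\Gamma$ is a line
through the origin.
\end{lemma}
\begin{proof}
Suppose not, so that $x=v/w$ is nonconstant on every component. For each
of the finitely many places $\xi$ of $\Gamma$ at infinity, let $m(\xi)$
be the ramification index of $x$ at $\xi$, and let
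$n(\xi)=-\min\{\ord_\xi v,\ord_\xi w\}>0$. The two forms
in~\eqref{eq:Phi} have no common zero in $\PP^1$. Hence $\Phi$ is finite
and sends $\xi$ to a place $\xi'$ at infinity, say with ramification
index $k$, and $kn(\xi')=4n(\xi)$. The duplication map on the $x$-line
has ramification indices at most $2$, so $km(\xi')\le2m(\xi)$. Thus
$m/n$ is smaller at $\xi'$ than at $\xi$. Choosing $\xi$ with $m/n$
minimal gives a contradiction.
\end{proof}

We next record how $\sigma$ varies with the curve. Define differential
forms in the variables $a,b,x$ by
\begin{gather*}
  \delta=\frac{d\Delta}{12\Delta},\qquad
  \kappa=\frac{9b\,da-6a\,db}{2\Delta},\\
  \phi=\frac{dx-2x\delta-(2x^2+\frac43a)\kappa}{2y},\qquad
  \psi=x\phi+y\kappa.
\end{gather*}

\begin{lemma}
\label{lem:diffeq}
We have
\begin{align}
  d\beta&=2\beta\delta+(\tfrac13a-\beta^2)\kappa,\label{eq:dbeta}\\
  d\zeta&=\zeta\delta-\psi+\beta(\phi-\zeta\kappa),\label{eq:dzeta}\\
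  d\sigma/\sigma&=\zeta\phi-\tfrac12(\zeta^2+x)\kappa-\delta.
  \label{eq:dsigma}
\end{align}
\end{lemma}
\begin{proof}
After multiplication by $\Delta$, these amount to identities between
homogeneous elements of $\hat R$. By the $q$-expansion principle, it
suffices to check them on the Tate curve with differential
$\omega\,du/u$, where $\omega$ is a new variable. Write $'$ for
$u\,\partial/\partial u$, and put $Z=\theta'/\theta$ and
$\wp=E_2/12-Z'$. Then
\begin{equation}
  \label{eq:tate}
  \begin{gathered}
  a=-\frac{E_4}{48\omega^4},\quad b=\frac{E_6}{864\omega^6},\quad
  x=\frac{\wp}{\omega^2},\quad y=\frac{\wp'}{2\omega^3},\\
  \sigma=\omega\theta,\quad \zeta=\frac Z\omega,\quad
  \beta=\frac{E_2}{12\omega^2}.
  \end{gathered}
\end{equation}
The heat equation for Jacobi's theta function and its first two
derivatives read
\begin{align*}
  q\partial_q\log\theta&=\tfrac12(Z^2-\wp)-\tfrac1{12}E_2,\\
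  q\partial_qZ&=Z(\tfrac1{12}E_2-\wp)-\tfrac12\wp',\\
  q\partial_q\wp&=Z\wp'+2\wp^2+\tfrac16E_2\wp-\tfrac1{36}E_4.
\end{align*}
The third of these, together with Ramanujan's equations for
$E_2,E_4,E_6$, gives
\begin{equation}
  \label{eq:tateforms}
  \kappa=\omega^2\frac{dq}q,\qquad
  \frac{d\omega}\omega=\beta\kappa-\delta,\qquad
  \phi-\zeta\kappa=\omega\frac{du}u.
\end{equation}
Now differentiate the second line of~\eqref{eq:tate}, and
use~\eqref{eq:tateforms} to eliminate $dq$, $d\omega$ and $du$.
\end{proof}

\begin{remark}
\label{rem:complex}
The same calculation shows that
\eqref{eq:dbeta}--\eqref{eq:dsigma} and~\eqref{eq:tateforms} hold for the
complex analytic functions defined by~\eqref{eq:tate}. In that setting
the periods of $dx/2y$ are $2\pi i\omega$ and $\omega\log q$, and the
elliptic logarithm is $\omega\log u$.
\end{remark}

\section{Rational values of the sigma function}
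\label{sec:special}

By twisting, we can move every curve into one of a few one-parameter
families. The following notation is in force through
Section~\ref{sec:curves}. Implied constants are absolute unless a
dependence is indicated.

\begin{itemize}
\item[$B,T$] integers with $B\ge T\ge10$ and $p\le e^T$.
\item[$\Ecal_t$] the curve $y^2=x^3+a_0tx+b_0t$, where $a_0,b_0\le e^T$
are positive integers. Its $j$-invariant is a nonconstant function of $t$.
\item[$t_0$] an integer with $0<t_0<p$ and $p\nmid H(a_0t_0,b_0t_0)$.
\item[$s$] the parameter $t-t_0$.
\item[$V$] the series of Section~\ref{sec:sigma} for $\Ecal_t$, so
$V(s,r)\in1+r\ZZ_p[[s,r]]$.
\end{itemize}

\begin{definition}
A point $(t,v,w)\in\QQ^3$ with $vw\ne0$ is \emph{special} if:
\begin{enumerate}
\item the logarithmic Weil heights of $t$ and of $(1:v:w)$ are at most
$T$ and $B$, respectively;
\item $s=t-t_0$ and $r=w/v$ lie in $p\ZZ_p$, and $v=V(s,r)$;
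\item $\Ecal_t$ is nonsingular, and its points with $x=1/r$ have infinite
order.
\end{enumerate}
\end{definition}

\begin{theorem}
\label{thm:special}
The special points have $O(p^2T^{13}B^7)$ distinct $t$-coordinates.
\end{theorem}

We prove this in the next two sections. We first show that it implies
Theorem~\ref{thm:count}.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $E$, $P$ and $B$ be as in that theorem. Omitting two $j$-invariants,
we may assume that $ab\ne0$. Let $c_\ell$ be the Tamagawa numbers of $E$.
Since $c_\ell\le\max\{4,\ord_\ell(16\Delta)\}$ at bad primes, we have
$\prod c_\ell\ll_\e X^\e$. The point
\[
  Q_0=\Bigl(\#E_{\mathrm{ns}}(\FF_p)\prod c_\ell\Bigr)P
\]
has everywhere nonsingular reduction and lies in the formal group at
$p$. On a minimal equation, $\sigma(Q_0)/d(Q_0)$ is an element of
$\ZZ_p^*$ with logarithm zero, so it is a $(p-1)$st root of unity. Hence
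$Q=(p-1)Q_0$ satisfies $\sigma(Q)^2=d(Q)^2$.

Passing to the equation $y^2=x^3+ax+b$ divides $\sigma$ by a divisor of
$6$. Thus $x(Q)$ and $\sigma(Q)^2$ are rational numbers whose logarithmic
heights are
\[
  \ll\hhat(Q)+\log X\ll_\e p^4X^\e B.
\]
Write $a=a_0a_1$ and $b=b_0b_1$, where $a_0,b_0$ are powers of $p$ and
$p\nmid a_1b_1$. Put $\lambda=a_1/b_1$ and $t=a_1^3/b_1^2$. Then
$\lambda$ and $t$ are $p$-adic units and
$(\lambda^2a,\lambda^3b)=(a_0t,b_0t)$. By the homogeneity of $\sigma$,
the point
\[
  \bigl(t,\;x(Q)\sigma(Q)^2,\;\sigma(Q)^2/\lambda\bigr)
\]
is special for $t_0\equiv t\pmod p$, with $T\ll\log X$ and with
$O_\e(p^4X^\e B)$ in place of $B$. There are $O(p\log^2X)$ choices for
$(a_0,b_0,t_0)$, and $(a_0,b_0,t)$ determines $j(E)$. Now apply
Theorem~\ref{thm:special}.
\end{proof}

\section{Auxiliary polynomials}
\label{sec:aux}

In this section we show that the special points lie on a small number of
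algebraic curves. We say that $F\in\ZZ[t,v,w]$ has \emph{type $L$} if its
degree in $(v,w)$ is at most $L$, its degree in $t$ is at most $LB/T$,
and its coefficients have absolute value at most $e^{LB}$.

\begin{proposition}
\label{prop:aux}
There are integers $L_1\ll BT^2$ and $L_2\ll B^2T^4$ with the following
properties.
\begin{itemize}
\item[(a)] Some nonzero polynomial $F$ of type $L_1$ vanishes at all
special points.
\item[(b)] Let $G$ be an irreducible factor of $F$ with $G\notin\ZZ[t]$.
Then some polynomial $F_G$ of type $L_2$, not divisible by $G$, vanishes
at all special points on the surface $G=0$.
\end{itemize}
\end{proposition}

We need three lemmas. For $F\in\ZZ[t,v,w]$, let
\[
  F^\sharp(s,r)=F(t_0+s,V,rV)\in\ZZ_p[[s,r]],
\]
so that $F$ and $F^\sharp$ take the same value at each special point. For
a set $\Sigma$ of special points and $M\ge1$, let $\nu(\Sigma,M)$ be the
least number of generators of the group of functions
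$\Sigma\to\ZZ/p^M\ZZ$ induced by elements of $\ZZ_p[[s,r]]$.

\begin{lemma}
\label{lem:box}
Let $\Mcal$ be a set of monomials $t^iv^jw^k$ of type $L$ with
\[
  \#\Mcal>4T\,\nu(\Sigma,4LB).
\]
Then there is a nonzero polynomial of type $L$, involving only monomials
from $\Mcal$, that vanishes on $\Sigma$.
\end{lemma}
\begin{proof}
Let $M=4LB$. There are at least $e^{LB\#\Mcal}$ combinations of the
monomials with integer coefficients in $[0,e^{LB}]$. They induce at most
$p^{M\nu(\Sigma,M)}$ functions modulo $p^M$, which is fewer because
$\log p\le T$. So the difference $F$ of two of them vanishes modulo $p^M$
on $\Sigma$. The value of $F$ at a special point is a rational number
whose numerator has absolute value at most
$\#\Mcal\cdot e^{3LB}\le e^{4LB}<p^M$. Hence $F$ vanishes on $\Sigma$.
\end{proof}

For a series $f=\sum c_{ij}s^ir^j$ we put
\[
  \mu(f)=\min_{i,j}\bigl\{\ord_p(c_{ij})+\tfrac12(i+j)\bigr\}.
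\]

\begin{lemma}
\label{lem:division}
If a nonzero series $g\in\ZZ_p[[s,r]]$ vanishes on $\Sigma$, then
$\nu(\Sigma,M)\le4M\mu(g)$.
\end{lemma}
\begin{proof}
The series over $\QQ_p$ with $\ord_p(c_{ij})+\frac12(i+j)\to\infty$ form
a ring that contains $\ZZ_p[[s,r]]$ and is complete for the valuation
$\mu$. Among the monomials of $g$ at which $\mu(g)$ is attained, let
$s^{i_0}r^{j_0}$ be lexicographically largest. The coefficients of $g$
are integral, so $i_0+j_0\le2\mu(g)$.

Let $f\in\ZZ_p[[s,r]]$. Divide the initial form of $f$ by that of $g$ in
the associated graded ring, lift the quotient and remainder, and repeat
with the error, whose valuation has increased by at least $\frac12$. In
the limit we obtain $f=f_1g+f_0$, where $\mu(f_0)\ge0$ and no monomial of
$f_0$ is divisible by $s^{i_0}r^{j_0}$. On $\Sigma$ we have $f=f_0$. The
coefficient of $(s/p)^i(r/p)^j$ in $f_0$ has valuation at least
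$\frac12(i+j)$. So modulo $p^M$, the function $f$ is a $\ZZ_p$-linear
combination of the functions $(s/p)^i(r/p)^j$ with $i+j<2M$ and with
$i<i_0$ or $j<j_0$. There are at most $2M(i_0+j_0)$ of these.
\end{proof}

The next lemma says that $\sigma$ cannot come very close to satisfying an
algebraic equation. The \emph{size} of a nonzero integer polynomial is
its total degree plus the logarithm of the sum of the absolute values of
its coefficients.

\begin{lemma}
\label{lem:notsmall}
Let $G\in\ZZ[t,v,w]$ be irreducible, of degree $g\ge1$ in $(v,w)$ and of
size at most $N$, where $N\ge gT$. Then $G^\sharp\ne0$ and
$\mu(G^\sharp)\ll gN$.
\end{lemma}
\begin{proof}
If $R\in\ZZ[t,r]$ is nonzero, then $\mu(R(t_0+s,r))$ is at most the size
of $R$, since the substitution preserves the degree and the content. It
therefore suffices to find a nonzero $R$ of size $O(gN)$ with
$\mu(R)\ge\mu(G^\sharp)$.

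Write $G(t,v,rv)=v^mG_1(t,r,v)$ with $v\nmid G_1$. Since $V$ is a unit,
$\mu(G_1(t,r,V))=\mu(G^\sharp)$. If $G$ is homogeneous in $(v,w)$, then
$G_1$ does not involve $v$ and we take $R=G_1$.

Otherwise, let $\Phi$ be the map~\eqref{eq:Phi} for $\Ecal_t$, let
$G_2(t,r,v)=G(t,\Phi(v,rv))$, and let $R$ be the resultant of $G_1$ and
$G_2$ with respect to $v$. These polynomials have size $O(N)$ and degree
$O(g)$ in $v$, so $R$ has size $O(gN)$ if it is nonzero.

If $R=0$, then $G$ divides $G(t,\Phi(v,w))$. By
Lemma~\ref{lem:invariant}, the curve $G=0$ over $\overline{\QQ(t)}$ then
contains a line through the origin. Its components are conjugate over
$\QQ(t)$, so $G$ is homogeneous, contrary to assumption. Thus $R\ne0$.

Finally, the duplication formula gives $G_2(t,r,V)=G^\sharp(s,r_2)$,
where $r_2\in r\ZZ_p[[s,r]]$ is the value of $1/x$ at the doubled point.
Hence $\mu(G_2(t,r,V))\ge\mu(G^\sharp)$. Since $R$ lies in the ideal of
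$\ZZ[t,r,v]$ generated by $G_1$ and $G_2$, we conclude that
$\mu(R)\ge\mu(G^\sharp)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:aux}]
(a) At special points $s$ and $r$ are divisible by $p$, so
$\nu(\Sigma,M)\le M^2$ for every $\Sigma$. There are at least
$L^3B/(2T)$ monomials of type $L$. This exceeds $4T(4LB)^2$ for
$L=L_1=129BT^2$, so Lemma~\ref{lem:box} applies.

(b) Let $g\le L_1$ be the degree of $G$ in $(v,w)$, and let $\Sigma$ be
the set of special points on $G=0$. Gelfond's inequality for the height
of a factor shows that $G$ has size $O(L_1B)$. So
Lemmas~\ref{lem:division} and~\ref{lem:notsmall} give
\[
  \nu(\Sigma,4LB)\ll gL_1LB^2.
\]
Regard $G$ as a polynomial in $v,w$ over $\QQ(t)$, and take its leading
monomial for a monomial order refining the degree. For $L\ge L_1$, let
$\Mcal$ be the set of monomials of type $L$ that are not divisible by
this one. No nonzero combination of them is divisible by $G$, and
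\[
  \#\Mcal\ge\frac{LB}T\left(\binom{L+2}2-\binom{L-g+2}2\right)
  \ge\frac{gL^2B}{2T}.
\]
Thus Lemma~\ref{lem:box} applies when $L=L_2$ is a sufficiently large
constant multiple of $L_1BT^2$.
\end{proof}

\section{Special points on an algebraic curve}
\label{sec:curves}

For a curve $W\subset\Aff^3$ that is irreducible over $\QQ$, let $d_W$
and $d'_W$ be the degrees of its closure in $\PP^1\times\PP^2$ with
respect to the hyperplane classes of the two factors. Thus the function
$t$ has degree $d_W$ on $W$, and any ratio of linear forms in $1,v,w$ has
degree at most $d'_W$.

\begin{proposition}
\label{prop:curve}
If $t$ is not constant on $W$, then the special points on $W$ have
$O\bigl(p^2Td_W(d'_W+1)\bigr)$ distinct $t$-coordinates.
\end{proposition}

We begin with two facts from $p$-adic analysis. By a \emph{disc} in a
curve over $\QQ_p$ we mean an analytic open subset with a
$\QQ_p$-isomorphism to $\{|\xi|<1\}$. Its $\QQ_p$-points satisfy
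$|\xi|\le1/p$.

\begin{lemma}
\label{lem:cover}
Let $C/\QQ_p$ be a smooth projective geometrically connected curve of
genus $\gamma$, let $t\in\QQ_p(C)^*$, and let $S\subset C(\CC_p)$ be a
finite set containing the zeros and poles of $t$. Let
$\Sigma\subset C(\QQ_p)\smallsetminus S$ be a set on which the values of
$t$ lie in $\ZZ_p$ and are pairwise incongruent modulo $p^k$, where
$k\ge1$. Then $\Sigma$ is covered by $O\bigl(p^2k(\gamma+\#S+1)\bigr)$
discs disjoint from $S$.
\end{lemma}
\begin{proof}
Stoll~\cite[\S5]{Stoll} shows that $C(\QQ_p)$ is covered by
$O(p(\gamma+1))$ discs and open annuli defined over $\QQ_p$. They are
fibers of the reduction map of a model of $C$, so they are pairwise
disjoint. (He takes $\gamma\ge2$. For $\gamma=0$ the assertion is clear,
and for $\gamma=1$ it follows from the Kodaira-N\'eron classification and
Tate's uniformization.)

Let $\Omega$ be one of these regions. We identify it with the open unit
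disc, from which a closed disc about $0$, the \emph{hole}, may have been
removed. Let $S'$ be $S\cap\Omega$, together with $0$ if there is a hole.
It suffices to cover $\Sigma\cap\Omega$ by $O(1+pk\#S')$ discs contained
in $\Omega\smallsetminus S$.

The discs $\{|\xi-c|<p^{-n}\}$ with $c\in\Sigma\cap\Omega$ and $n\ge0$
form a tree in which each vertex has at most $p$ children. Call such a
disc \emph{marked} if it meets $S'$. Each disc in the tree either
contains the hole or misses it, so the unmarked ones lie in
$\Omega\smallsetminus S$. The maximal unmarked discs cover
$\Sigma\cap\Omega$. So we must show that only $O(k\#S')$ marked discs
have an unmarked child.

The marked discs cut out at most $2\#S'$ different subsets of $S'$,
because any two of these subsets are nested or disjoint. The discs that
cut out a given subset form a chain $D_1\supset\dots\supset D_m$ of
consecutive generations, with a common center $c$. On the open annulus
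between $D_1$ and $D_m$ the function $t$ has no zeros or poles, so
\[
  t=c_0(\xi-c)^n(1+f),
\]
where $f$ is a Laurent series in $\xi-c$ with no constant term and
$|f|<1$. If $l\le m-2$ and $D_l$ has an unmarked child, then $\Sigma$
meets the circle about $c$ whose radius is that of $D_{l+1}$.

If $n\ne0$, then $\ord_p(t)$ takes different values on different circles,
so at most $k+1$ circles meet $\Sigma$. Suppose that $n=0$ and that some
circle meets $\Sigma$. Then $|c_0|\le1$, and $|f|\le p^{-k}$ on the
circles that are at least $k$ steps from both ends of the annulus. These
circles together contain at most one point of $\Sigma$. In either case
only $O(k)$ values of $l$ occur.
\end{proof}

\begin{lemma}
\label{lem:DR}
Let $\Vcal$ be a $\CC_p$-vector space of analytic functions on
$\{|\xi|<1\}$, of dimension $m\le5$, whose Wronskian has no zeros. Then a
nonzero $f\in\Vcal$ has at most $9$ zeros with $|\xi|\le1/p$.
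\end{lemma}
\begin{proof}
There are analytic functions $g_{n,j}$ on the disc such that
\[
  f^{(n)}/n!=\sum_{j<m}g_{n,j}f^{(j)}\qquad\text{for all $f\in\Vcal$.}
\]
The theorem of Dwork and Robba~\cite{DR} (see
also~\cite[Theorem~IV.3.1]{DGS}) says that $|g_{n,j}|\le n^{m-1}$ for
$n\ge1$. So the Taylor coefficients of $f$ satisfy
$|c_n|\le n^4\max_{j\le4}|c_j|$. The number of zeros in question is the
largest $n$ maximizing $|c_n|p^{-n}$. If this $n$ is positive, then
$n^4\ge p^{n-4}\ge5^{n-4}$, so $n\le9$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:curve}]
Let $N=d_W(d'_W+1)$, let $C$ be the smooth projective model of $W$, and
choose one special point on $W$ for each $t$-coordinate that occurs.

For a suitable integer $c$, the functions $t$ and $v+cw$ generate the
function field of $W$. They satisfy an irreducible equation of degree
$d_W$ in $v+cw$ and at most $d'_W$ in $t$. We discard the $O(N)$ points
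at which the discriminant of this equation vanishes. Each remaining point
comes from a unique point of $C$, which is therefore rational. We may
assume that some point remains, and then $C$ is geometrically connected
of genus at most $N$. Note that $v$, $w$ and $y^2=x^3+ax+b$ are nonzero
functions on $C$, where $x=v/w$, $a=a_0t$ and $b=b_0t$.

We first construct a linear differential system. Pull back the forms of
Section~\ref{sec:sigma} to $C$, and put $\chi=dw/w+2\delta+x\kappa$.
Wherever $\rho=\log(w/\sigma^2)$ is defined, \eqref{eq:dsigma} gives
\begin{equation}
  \label{eq:drho}
  d\rho=\chi-2\zeta\phi+\zeta^2\kappa.
\end{equation}
Suppose that $\omega$ satisfies $d\omega=\omega(\beta\kappa-\delta)$.
Then \eqref{eq:dbeta}, \eqref{eq:dzeta} and~\eqref{eq:drho} show that
\begin{equation}
  \label{eq:solution}
  (Y_1,\dots,Y_5)=\omega\cdot(1,\;\beta,\;\zeta,\;\rho,\;\beta\rho+\zeta^2)
\end{equation}
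is a solution of
\begin{equation}
  \label{eq:system}
  \begin{aligned}
  dY_1&=-\delta Y_1+\kappa Y_2,\\
  dY_2&=\tfrac13a\kappa Y_1+\delta Y_2,\\
  dY_3&=-\psi Y_1+\phi Y_2,\\
  dY_4&=-\delta Y_4+\kappa Y_5+\chi Y_1-2\phi Y_3,\\
  dY_5&=\tfrac13a\kappa Y_4+\delta Y_5+\chi Y_2-2\psi Y_3.
  \end{aligned}
\end{equation}
The first two equations are the Picard-Fuchs system of $\Ecal_t$.

If a function $f$ on $C$ has degree $O(N)$, then so does $df/dt$, since
the genus of $C$ and the degree of $t$ are at most $N$. Hence, after
replacing $Y_3$ by $Y_3/y$, the system takes the form $dY/dt=AY$, where
the entries of $A$ are rational functions on $C$ of degree $O(N)$. Define
row vectors by
\[
  A_0=(0,0,0,1,0),\qquad A_{k+1}=dA_k/dt+A_kA,
\]
so that $d^kY_4/dt^k=A_kY$ for every solution $Y$. Let $m\le5$ be the
least index for which $A_m$ is a combination of $A_0,\dots,A_{m-1}$ over
$\QQ(C)$. This relation is a monic differential equation of order $m$ for
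$Y_4$, and its coefficients have degree $O(N)$ by Cramer's rule.

Let $S$ consist of the poles of these coefficients and of the entries of
$A$, together with the zeros and poles of $t$, $t-t_0$, $v$, $w$, $y^2$,
$\Delta$ and $dt$. Then $\#S\ll N$, and we discard the points that lie in
$S$. Distinct $t$-coordinates of special points are incongruent modulo
$p^{3T}$. So Lemma~\ref{lem:cover} covers the remaining points by
$O(p^2TN)$ discs disjoint from $S$. Let $U$ be one of these discs that
contains a special point. We will show that it contains at most $9$.

A function without zeros or poles on $U$ has constant absolute value, and
it has an analytic square root over $\CC_p$. Thus $|s|\le1/p$ and
$|r|\le1/p$ throughout $U$, and $y,\sigma,\zeta,\beta$ are analytic on
$U$. The function $w/\sigma^2=v/V$ has no zeros and equals $1$ at the
special points. Hence $|w/\sigma^2-1|<1$ on $U$, and $\rho$ is an
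analytic function on $U$ that vanishes at the special points.

We can also find $\omega$ analytic and without zeros on $U$. If
$\Ecal_{t_0}$ has good reduction, then
$\beta\kappa-\delta\in\ZZ_p[[s]]\,ds$, and the exponential of its
primitive converges for $|s|\le1/p$. If the reduction is nodal, then the
Tate parameter $q$ is analytic on $U$, and by~\eqref{eq:tate}
and~\eqref{eq:tateforms} we may take for $\omega$ a square root of the
unit $-aE_6(q)/(18bE_4(q))$.

Every analytic differential on $U$ has an analytic primitive. If
$d\tau=\kappa/\omega^2$, then $(\omega,\omega\beta)$ and
$(\omega\tau,\omega\beta\tau+\omega^{-1})$ are solutions of the
Picard-Fuchs system with determinant $1$. By integration and variation of
constants, the whole system~\eqref{eq:system} has five independent
analytic solutions on $U$. Their fourth coordinates span a space $\Vcal$
of dimension $m$, because $A_0,\dots,A_{m-1}$ are independent. The
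Wronskian of $\Vcal$ has no zeros, since $\Vcal$ is the solution space of
a monic equation without singularities on $U$ and $dt$ does not vanish
there. As $\omega\rho\in\Vcal$, Lemma~\ref{lem:DR} gives the desired
bound, provided that $\rho$ is not identically zero.

Suppose then that $\rho=0$. We have $\kappa\ne0$, since the $j$-invariant
is nonconstant on $C$. So~\eqref{eq:drho} shows that $\zeta$ is an
algebraic function on $C$. By~\eqref{eq:dzeta}, either $\beta$ is
algebraic as well, or $\phi=\zeta\kappa$. In either case we have
identities among algebraic functions, and we may embed their field of
definition in $\CC$.

An algebraic solution $\beta$ of~\eqref{eq:dbeta} defines a line
$Y_2=\beta Y_1$ of solutions of the Picard-Fuchs system that is preserved
by a subgroup of finite index in the monodromy group. This is impossible,
since the monodromy group has finite index in $\mathrm{SL}_2(\ZZ)$.

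Hence $\phi=\zeta\kappa$, and so the algebraic function $\zeta$
satisfies~\eqref{eq:dzeta} whatever function is substituted for $\beta$.
On a small complex disc in $C$, choose a uniformization~\eqref{eq:tate},
and denote its functions by $q,u,\omega_\infty,\beta_\infty,\zeta_\infty$
(Remark~\ref{rem:complex}). Both $\zeta$ and $\zeta_\infty$
satisfy~\eqref{eq:dzeta} with $\beta_\infty$, from which it follows that
$\omega_\infty(\zeta-\zeta_\infty)$ is a constant $c_1$.
Then~\eqref{eq:tateforms} gives
\[
  \frac{du}u=\frac{(\zeta-\zeta_\infty)\kappa}{\omega_\infty}
  =c_1\frac{dq}q.
\]
Thus the elliptic logarithm of the point $(x,y)$ is a constant linear
combination of the periods. By Manin's theorem of the
kernel~\cite{Manin}, a point with this property on a nonisotrivial
elliptic curve over a complex function field has finite order. Then so do
all of its specializations to nonsingular fibers, contrary to
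condition~(3) in the definition of a special point. Hence $\rho\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:special}]
Let $F$ be as in Proposition~\ref{prop:aux}. The factors of $F$ in
$\ZZ[t]$ account for at most $L_1B$ values of $t$. Every other special
point lies on a component $W$ of one of the curves $G=F_G=0$. Applying
B\'ezout's theorem in $\PP^1\times\PP^2$ and summing over $G$, we find
that
\[
  \sum_Wd_W\le L_1L_2,\qquad \sum_Wd'_W\le2L_1L_2B.
\]
In particular, at most $2L_1L_2B$ components have $t$ constant. By
Proposition~\ref{prop:curve}, the others contribute
\[
  \ll p^2T(L_1L_2)^2B\ll p^2T^{13}B^7
\]
values of $t$.
\end{proof}

\section{The average of $L'(E,1)$}
\label{sec:average}

In this section we prove Theorem~\ref{thm:average}. We drop the notation
of Section~\ref{sec:special}, write $\bfe(x)=e^{2\pi ix}$, and allow
implied constants to depend on a small number $\e>0$. Fix a smooth
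compactly supported function $\Psi\ge0$ on $\RR^2$ with $\Psi\ge1$ on
$[-1,1]^2$, and put
\[
  \langle f\rangle=X^{-5/6}\sum_{a,b\in\ZZ}
  \Psi(aX^{-1/3},bX^{-1/2})f(a,b).
\]
For any pair $(a,b)$ and any prime $\ell\ge5$, let
\[
  \lambda(\ell)=-\ell^{-1/2}\sum_{x\bmod\ell}
  \left(\frac{x^3+ax+b}\ell\right),
\]
and define $\lambda(n)$ for all $n$ by
\[
  \Dcal(s)=\sum_{n\ge1}\frac{\lambda(n)}{n^{1/2+s}}
  =\prod_{\ell\ge5}\left(1-\frac{\lambda(\ell)}{\ell^{1/2+s}}
  +\frac{\mathbf 1_{\ell\nmid\Delta}}{\ell^{1+2s}}\right)^{-1}.
\]
Then $\lambda(n)\ll n^\e$, and $\lambda(\ell^k)$ depends only on $(a,b)$
modulo $\ell$. The next lemma is proved by the method that
Heath-Brown~\cite{HB} and Young~\cite{Young} use for this family.

\begin{lemma}
\label{lem:poisson}
Let $n,c\le X$ be positive integers, with $n>1$ squarefree and prime to
$6c$. If $f(a,b)$ is periodic modulo $c$ and $|f|\le1$, then
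\[
  \langle\lambda(n)f\rangle\ll X^\e\bigl(cX^{-1/3}+nc^3X^{-1}\bigr).
\]
\end{lemma}
\begin{proof}
Up to a sign depending on $n$, the formula defining $\lambda(\ell)$ holds
for $\lambda(n)$, with the Jacobi symbol. Summing first over $b$, which
gives a Gauss sum, and then over $a$, we obtain
\[
  \sum_{a,b\bmod n}\lambda(n)\,\bfe\Bigl(\frac{ha+kb}n\Bigr)
  =\varepsilon_n\,n\left(\frac kn\right)
  \bfe\Bigl(-\frac{h^3\bar k^2}n\Bigr),
\]
where $|\varepsilon_n|=1$, a bar denotes the inverse modulo the
denominator, and the right side is zero unless $\gcd(k,n)=1$.

Put $H=ncX^{-1/3}$ and $K=ncX^{-1/2}$. We split the pairs $(a,b)$ into
classes modulo $c$ and apply Poisson summation modulo $nc$. This gives
\[
  |\langle\lambda(n)f\rangle|
  \le\frac1n\max_{a_0\bmod c}\sum_{\gcd(k,n)=1}|S_k|,
\]
where
\[
  S_k=\sum_{h\in\ZZ}\hat\Psi\Bigl(\frac hH,\frac kK\Bigr)
  \bfe\Bigl(-\frac{h^3\,\overline{ck^2}}n+\frac{\bar na_0h}c\Bigr).
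\]
We have $k\ne0$ because $n>1$, and the terms with $|k|>KX^\e$ are
negligible. Let $q=ck^2$. Using $\bar q/n+\bar n/q\equiv1/(nq)\pmod1$,
and then Poisson summation modulo $q$, we find that
\[
  S_k=\sum_hg(h)\,\bfe\Bigl(\frac{\bar n(h^3+a_0k^2h)}q\Bigr)
  =\frac1q\sum_{m\in\ZZ}C(m)\,\hat g\Bigl(\frac mq\Bigr),
\]
where
\begin{align*}
  g(h)&=\hat\Psi\Bigl(\frac hH,\frac kK\Bigr)
  \bfe\Bigl(-\frac{h^3}{nq}\Bigr),\\
  C(m)&=\sum_{h\bmod q}\bfe\Bigl(\frac{\bar n(h^3+a_0k^2h)+mh}q\Bigr).
\end{align*}

Replacing $h$ by $h+ck$ multiplies the summand of $C(m)$ by
$\bfe((3\bar nh^2+m)/k)$. So only the $h$ with $3h^2\equiv-mn\pmod k$
contribute. If $k_0^2$ is the largest square dividing $k$, it follows
that
\[
  C(0)\ll\frac{qk_0}{|k|},\qquad C(m)\ll X^\e\,\frac{q\gcd(m,k)}{|k|}.
\]
Next, $\hat g(0)\ll H$. Since $H^3/(nq)=K^2/k^2$, integration by parts
gives
\[
  \hat g(m/q)\ll\frac q{|m|}\Bigl(1+\frac{K^2}{k^2}\Bigr)
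  \qquad(m\ne0),
\]
and a second integration by parts shows that the terms with $|m|$ beyond
a fixed power of $X$ are negligible. Therefore
\[
  S_k\ll X^{O(\e)}\Bigl(\frac{Hk_0}{|k|}+c|k|+\frac{cK^2}{|k|}\Bigr).
\]
The sum over $0<|k|\le KX^\e$ is $\ll X^{O(\e)}(H+cK^2)$. Dividing by $n$
and renaming $\e$ proves the lemma.
\end{proof}

\begin{corollary}
\label{cor:correlation}
We have
\[
  \sum_{m_1m_2\le X^{2/3+2\e}}
  \frac{|\langle\lambda(m_1)\lambda(m_2)\rangle|}{\sqrt{m_1m_2}}
  \ll X^{O(\e)}.
\]
\end{corollary}
\begin{proof}
We may assume that $m_1m_2$ is prime to $6$. Write $m_1m_2=nn'$ with $n$
squarefree, $n'$ squarefull and $\gcd(n,n')=1$. Then
$\lambda(m_1)\lambda(m_2)=\lambda(n)f$, where $f\ll X^\e$ is periodic
modulo the radical $c$ of $n'$, and $c\le\sqrt{n'}$. Let
$Z=X^{2/3+2\e}$. By the divisor bound and Lemma~\ref{lem:poisson}, the
terms with a given $n'$ contribute
\[
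  \ll\frac{X^{O(\e)}}{\sqrt{n'}}
  \left(1+\frac c{X^{1/3}}\Bigl(\frac Z{n'}\Bigr)^{1/2}
  +\frac{c^3}X\Bigl(\frac Z{n'}\Bigr)^{3/2}\right)
  \ll\frac{X^{O(\e)}}{\sqrt{n'}},
\]
where the first term comes from $n=1$. The sum of $1/\sqrt{n'}$ over
squarefull $n'\le Z$ is $O(\log X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:average}]
Let $U=X^{2/3}$, and for each pair $(a,b)$ of nonzero weight put
\[
  I=\frac1{2\pi i}\int_{\Re s=2}\Dcal(s)U^se^{s^2}\frac{ds}{s^2}
  =\sum_{n\ge1}\frac{\lambda(n)}{\sqrt n}\,\eta\Bigl(\frac nU\Bigr).
\]
The function $\eta$ is independent of $(a,b)$ and satisfies
$\eta(y)\ll_Ay^{-A}$ for every $A>0$. So the terms with $m_2=1$ in
Corollary~\ref{cor:correlation} show that
$\langle I\rangle\ll X^{O(\e)}$. This remains true if we omit the
$O(X^{1/6})$ pairs with $\Delta=0$, since each has $I\ll X^{1/2}$.

Now let $\Delta\ne0$. Let $E$ be the corresponding curve, $N$ its
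conductor, and $u$ the product of the primes $\ell\ge5$ at which the
equation is not minimal. Then $Nu^{12}\ll X$ and
\[
  \Dcal(s)=\Pi(s)L(E,1+s),
\]
where $\Pi$ is the product of the inverse Euler factors at the primes
dividing $6u$. By Hasse's bound, $\Pi(0)\gg X^{-\e}$ and
$\Pi'(0)/\Pi(0)=o(\log X)$. The functional equation reads
$\Dcal(s)=\gamma(s)\Dcal(-s)$, with
\[
  \gamma(s)=\pm\Bigl(\frac N{4\pi^2}\Bigr)^{-s}
  \frac{\Gamma(1-s)\,\Pi(s)}{\Gamma(1+s)\,\Pi(-s)}.
\]
This factor is holomorphic for $\Re s\le0$, and on the line $\Re s=-A$ it
is $\ll_AX^{A+\e}(1+|s|)^{2A}$.

Moving the line of integration to $\Re s=-1/\e$ gives $I=R+J$, where $J$
is the new integral and
\[
  R=\Dcal'(0)+\Dcal(0)\log U.
\]
In $J$ we apply the functional equation and expand $\Dcal(-s)$ as a
Dirichlet series. The terms with $m>X^{1/3+\e}$ contribute $O(1)$. For
the other terms we move back to $\Re s=-\e$, obtaining
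\[
  J\ll1+X^{2\e}\int_{-\infty}^\infty
  \biggl|\sum_{m\le X^{1/3+\e}}\frac{\lambda(m)}{m^{1/2+\e+iy}}\biggr|
  e^{-y^2/2}\,dy.
\]
By Cauchy's inequality and Corollary~\ref{cor:correlation}, the average
of the right side is $\ll X^{O(\e)}$. Setting $R=0$ when $\Delta=0$, we
conclude that $\langle R\rangle\ll X^{O(\e)}$.

It remains to observe that $R\ge0$ for both signs of the functional
equation. If the sign is $-1$, then $R=\Pi(0)L'(E,1)$, and
$L'(E,1)\ge0$ by~\cite{GZ}. If the sign is $+1$, then
$L'(E,1)=(-\frac12\log N+O(1))L(E,1)$, so
\[
  R=\Pi(0)L(E,1)\bigl(\tfrac23\log X-\tfrac12\log N+o(\log X)\bigr).
\]
This is nonnegative for large $X$, because $N\ll X$ and
$L(E,1)\ge0$~\cite{Guo}. We may therefore drop from $\langle R\rangle$
all terms except those for curves of analytic rank one in $\Fcal(X)$.
These have weight at least $1$ and satisfy $R\gg X^{-\e}L'(E,1)$, which
proves the theorem.
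\end{proof}

\section{Nonvanishing of $p$-adic heights}
\label{sec:conclusion}

We recall the two leading term formulas that we need. Let $E/\QQ$ have
analytic rank one. By the theorems of Gross, Zagier~\cite{GZ} and
Kolyvagin~\cite{Kol}, the group $E(\QQ)$ has rank one and the
Tate-Shafarevich group $\Sha(E)$ is finite. Let $P$ generate $E(\QQ)$
modulo torsion, let $\Omega_E$ be the real period, and normalize $\hhat$
so that $\hhat(P)$ is the regulator. Put
\[
  S(E)=\frac{L'(E,1)\,(\#E(\QQ)_\tors)^2}{\Omega_E\,\hhat(P)\prod c_\ell}.
\]

\begin{theorem}
\label{thm:BSD}
Let $E/\QQ$ have analytic rank one.
\begin{itemize}
\item[(a)] We have $S(E)=\#\Sha(E)$.
\item[(b)] If $E$ has good ordinary or nonsplit multiplicative reduction
at $p$, then $L_p(E,1)=0$ and
\[
  L_p'(E,1)=\varepsilon_p\,h_p(P)\,
  \frac{S(E)\prod c_\ell}{(\#E(\QQ)_\tors)^2},
\]
where $\varepsilon_p\ne0$ is the product of the Euler factor and the
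normalizing constant prescribed by~\cite{MTT}.
\end{itemize}
\end{theorem}
\begin{proof}
The main theorem of~\cite{OAI} gives the full Birch and Swinnerton-Dyer
formula for every $E/\QQ$ whose $\ell^\infty$-Selmer group has corank at
most one for some prime $\ell$. This includes~(a). Part~(b) is due to
Perrin-Riou~\cite{PR} for good reduction and to Disegni for
multiplicative reduction; see~\cite[Theorem~A]{Dis}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first remove three sets of curves, each of size $O(X^{5/6-1/40})$.
The first consists of the $O(X^{1/2})$ curves with $ab=0$. The second
consists of the curves of analytic rank one with $L'(E,1)>X^{1/39}$,
and is bounded by Theorem~\ref{thm:average}. The third consists of the
curves with $ab\ne0$ for which some integer $k>X^{1/160}$ satisfies
$k^2|a$ and $k^3|b$. It has
\[
  \ll\sum_{k>X^{1/160}}X^{5/6}k^{-5}\ll X^{5/6-1/40}
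\]
elements. The curves with $ab\ne0$ and a given $j$-invariant have the form
$(a,b)=(k^2a_1,k^3b_1)$ for fixed integers $a_1,b_1$ and $k\in\ZZ$. So
each $j$-invariant occurs at most $2X^{1/160}$ times among the curves that
remain.

Let $E$ be a remaining curve of analytic rank one, with generator $P$.
Integrating $dx/y$ over $x\ge2X^{1/6}$ shows that
$\Omega_E\gg X^{-1/12}$. The torsion subgroup is bounded by Mazur's
theorem, and $S(E)\ge1$ by Theorem~\ref{thm:BSD}(a). Hence
\[
  \hhat(P)\ll X^{1/12+1/39}.
\]
If $h_p$ vanishes at some point of infinite order, then $h_p(P)=0$. By
Theorem~\ref{thm:count}, the curves for which this happens at some
ordinary prime $5\le p\le X^{1/1000}$ have
\[
  \ll_\e X^{\frac{32}{1000}+\frac7{12}+\frac7{39}+\e}\ll X^{4/5}
\]
distinct $j$-invariants. So there are $O(X^{4/5+1/160})$ such curves, and
$\frac45+\frac1{160}<\frac56-\frac1{40}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:MTT}]
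Theorem~\ref{thm:main} and Theorem~\ref{thm:BSD}(b) show that $L_p(E,s)$
vanishes to order exactly one at $s=1$, which is the rank of $E(\QQ)$.
The two parts of Theorem~\ref{thm:BSD} together give the leading
coefficient predicted in~\cite{MTT}.
\end{proof}

\begin{remark}
We have not tried to optimize the exponents. Any bound in
Theorem~\ref{thm:count} with $B^7$ replaced by $B^\theta$ for some
$\theta<10$ would give a power saving in Theorem~\ref{thm:main}.
\end{remark}

\end{document}
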